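\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2.5cm,2.5cm}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}

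\title{Masur--Veech random flat spheres\\ and the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a flat sphere of unit area with $n$ cone points of angle $\pi$ and $n-4$ cone points of angle $3\pi$, chosen according to the Masur--Veech measure. We prove that this surface, with distances multiplied by a constant times $n^{1/4}$, converges to the Brownian sphere in the Gromov--Prokhorov sense. We also show that the affine action of a matrix of $SL_2(\R)$, even one of norm $n^{\log n}$, leaves typical distances asymptotically unchanged.
\end{abstract}

\tableofcontents

\section{Introduction}

A flat sphere is a topological sphere obtained by gluing the sides of finitely many Euclidean polygons by translations and half-turns, up to cutting and pasting. Equivalently, it is a meromorphic quadratic differential of finite area on the Riemann sphere. We deal with the generic case, where there are $n$ cone points of angle $\pi$, called \emph{poles}, and $n-4$ cone points of angle $3\pi$, called \emph{zeros}. These surfaces form the principal stratum $\QQ_n=\QQ(1^{n-4},-1^n)$, a dense open subset of the cotangent bundle of the moduli space $\mathcal M_{0,n}$. Masur \cite{Mas} and Veech \cite{Vee} defined a canonical finite measure on the surfaces of unit area, so that one can speak of a random flat sphere with $n$ poles.

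The large-scale geometry of many random surfaces of genus zero is described by the Brownian sphere $(\mathbf m_\infty,D^*,\vol)$. Le Gall \cite{LG} and Miermont \cite{Mie} obtained this space as the limit of random planar maps. Budd and Curien \cite{BC} showed that it is also the limit of Weil--Petersson random hyperbolic spheres with many cusps.

One expects the same limit for the Masur--Veech measure. Indeed, Kazakov, Staudacher and Wynter \cite{KSW} found that quadrangulations which are flat away from sparse curvature defects still have the exponents of pure gravity. The rigorous results on random flat surfaces concern volumes, counting problems and cylinder decompositions \cite{AEZ1,AEZ2,DGZZ}, or the covering radius in large genus \cite{MRR}. Closest to our question is the recent work of Rafi and Zorich \cite{RZ} on spheres with a single zero, which look like a shrinking core with long thin spikes. In the principal stratum, even the order of magnitude of typical distances was unknown, as far as we are aware. Our main result gives the scaling limit.

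\begin{theorem}\label{Th1}
Let $X_n$ be a Masur--Veech random surface of unit area in $\QQ_n$, and let $D_n$ be its flat distance. There is a constant $\mathbf c\in(0,\infty)$ such that
\[
\big(X_n,\ \mathbf c\,n^{1/4}D_n,\ \area\big)\xrightarrow[n\to\infty]{(d)}(\mathbf m_\infty,D^*,\vol)
\]
in the Gromov--Prokhorov topology.
\end{theorem}

This means that the matrix of distances between any fixed number of independent uniform points converges in distribution \cite{GPW}. Our proof does not give the value of $\mathbf c$. We make no claim about the Gromov--Hausdorff topology. There we expect convergence to fail, because of long cylinders of negligible area like those of \cite{RZ}.

The group $SL_2(\R)$ acts on flat spheres by deforming the polygons linearly, and it preserves the Masur--Veech measure. Our second result says that this action is invisible at large scales.

\begin{theorem}\label{Th2}
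Let $A_n\in SL_2(\R)$ be deterministic, with $\|A_n\|\le n^{\log n}$. Let $D_n^{A_n}$ be the flat distance of $A_nX_n$, viewed as a distance on $X_n$. If $y,z$ are independent uniform points of $X_n$, then
\[
n^{1/4}\big|D_n^{A_n}(y,z)-D_n(y,z)\big|\xrightarrow[n\to\infty]{}0\quad\text{in probability.}
\]
\end{theorem}

The proofs in \cite{LG,Mie,BC} start from a coding by labeled trees in which labels are distances. We know of no tractable coding of this kind for the Masur--Veech measure. Instead, we round the vertical coordinates of the singular points, using a grid that is twice as coarse for zeros as for poles. All horizontal leaves then close up. Thanks to this choice of grids, one connected component of the union of the singular leaves has size of order $n$, and this component is coded by a labeled Galton--Watson tree. The flat distance becomes a first-passage percolation distance on it. Rounding underlies the volume computations of \cite{AEZ1,DGZZ}, and our approximation is a quantitative form of the equidistribution of expanding horospheres (compare \cite{Mir}). A reduction to first-passage percolation on a giant core was used for cubic planar graphs in \cite{AFL,Stu}.

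Curien and Le Gall \cite{CLG} and Leh\'ericy \cite{Leh} proved that first-passage percolation distances on random maps are asymptotically proportional to the graph distance. From these papers we take the decomposition into bands and the use of coalescing geodesics. Our bound on the cost of horizontal moves is the block-thickness argument of Curien, Hutchcroft and Nachmias \cite{CHN}, as adapted in \cite{Leh}. Two further ingredients are needed, because the mesh of the grid tends to $0$ and the weights degenerate with $n$. The first is that a vertical segment of length $L$ visits only a power of $\log L$ cylinders (Proposition \ref{Pvis}). The second is a quantitative replacement for the subadditive ergodic theorem (Theorem \ref{Tfpp}).

We recall known results in Section \ref{Sprel}. Section \ref{Slayer} introduces the rounded model and its coding. Section \ref{Stools} contains estimates on vertical segments, thin cylinders and labeled trees. First-passage percolation is studied in Section \ref{Sfpp}, and Theorems \ref{Th1} and \ref{Th2} are proved in Section \ref{Smain}.

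\section{Preliminaries}\label{Sprel}

Throughout, $n\ge5$, poles are labeled and zeros are not. The letters $c,C$ denote positive constants that may change from line to line. The real parameter $t$ is always large, and we omit integer parts when they play no role.

\paragraph{The Masur--Veech measure.}
Join the singular points of a surface of $\QQ_n$ by a tree of arcs, and delete an arc ending at a leaf. The holonomy vectors of the other arcs give local coordinates $\sx+i\sy\in E\oplus iE$, with $E=\R^{2n-6}$. Intrinsically, $E$ is the anti-invariant cohomology of the orientation double cover. We set $g_t(\sx+i\sy)=e^t\sx+ie^{-t}\sy$.

Let $\Gamma\subset E$ be the lattice of classes that have an integer period along every path from a zero to a zero. It has index $2^{n-5}$ in $\Gamma'=(\frac12\Z)^{2n-6}$. We normalize Lebesgue measure on $E$ so that $\Gamma$ has covolume one, and we define the probability measure
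\[
\bM_n=\mathsf m_n^{-1}e^{-\area}\,d\sx\,d\sy .
\]
Under $\bM_n$, the area has the Gamma law of parameter $2n-6$, and the surface rescaled to unit area is distributed as $X_n$.

\paragraph{Volumes and short saddle connections.}
By \cite[Theorem 1.1]{AEZ2}, the volume of the stratum is $2\pi^2(\pi^2/2)^{n-4}$, for labeled zeros, area $1/2$ and the lattice $\Gamma'$. This volume is also the limit of the normalized counts of lattice points \cite[Section 2.3]{AEZ1}. To pass to our conventions we multiply by $2^{2n-7}(2n-7)!/(4^{n-5}(n-4)!)$, which gives
\begin{equation}\label{Evol}
\mathsf m_n=16\,\frac{(2n-6)!}{(n-3)!}\Big(\frac{\pi^2}2\Big)^{n-3},\qquad
\frac{\theta^n\mathsf m_n}{n!}\sim c\,n^{-7/2},\quad\text{where }\theta=\frac1{2\pi^2}.
\end{equation}
Let $\sys$ be the length of the shortest saddle connection. Then
\begin{equation}\label{Esys}
\bM_n(\sys\le\delta)\le n^C\delta^2 .
\end{equation}
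This follows from the Siegel--Veech formula and the constants computed in \cite[Section 4]{AEZ2}. Indeed, the constant of a saddle connection between two given distinct singular points is bounded. That of a configuration separating $j$ given singular points from the others is at most $n^C\binom{2n-4}{j}^{-1}$. So the sum of all the constants is polynomial in $n$.

\paragraph{Planar metric graphs.}
Consider connected planar maps whose vertices have degree $1$ or $3$, with Lebesgue measure on their edge lengths. Suppose that faces and leaves are labeled from $1$ to $k$, and give perimeter $0$ to the leaves. Set $I(b,r)=\sum_{j\ge0}(b/2)^{2j}r^j/j!^2$, which is the Bessel function $I_0(b\sqrt r)$. By Kontsevich's formula \cite{Kon}, extended to graphs with leaves in \cite[Theorem 1.1]{AEZ1}, the density of the face perimeters is
\begin{equation}\label{Ekon}
P_k(b_1,\dots,b_k)=\tfrac12\,(k-3)!\ [r^{k-3}]\prod_{i=1}^kI(b_i,r).
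\end{equation}

\paragraph{The Brownian sphere.}
Let $\mathbf e$ be a normalized Brownian excursion and $\mathcal Z$ the head of the Brownian snake driven by $\mathbf e$, both indexed by the circle $\R/\Z$. Then $D^*$ is the largest pseudo-metric that vanishes on pairs coding the same point of the tree of $\mathbf e$, and satisfies $D^*(s,s')\le\mathcal Z_s+\mathcal Z_{s'}-2\min_J\mathcal Z$ for both arcs $J$ between $s$ and $s'$. The space $\mathbf m_\infty$ is the quotient, and $\vol$ is the image of Lebesgue measure. For independent uniform $U,U'$ we have \cite{LG}
\begin{equation}\label{Ereroot}
D^*(U,U')\overset{(d)}=\mathcal Z_U-\min\mathcal Z .
\end{equation}

\section{The layered sphere}\label{Slayer}

\subsection{Definition of the model}\label{Sdef}

A surface $S\in\QQ_n$ is \emph{layered} if $\sy\in\Gamma$. Let $\sigma_n$ be the product of $d\sx$ and the counting measure on $\Gamma$. We set
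\[
\bP_n=\mathsf m_n^{-1}e^{-\area}\sigma_n,\qquad \sigma=\sum_n\frac{\theta^n}{n!}\,e^{-\area}\sigma_n .
\]
Proposition \ref{Pround} will show that $\bP_n$ is a probability measure.

In a layered surface, the vertical displacement from a zero to a given point is defined up to sign and up to an integer. Zeros are at integer levels, and poles are at integer or half-integer levels. So all regular horizontal leaves are closed. The components of the union of the singular leaves are planar metric graphs, which we call \emph{layers}, following \cite{AEZ1}. A layer without zeros, and in particular a layer at a half-integer level, is a segment between two poles.

The complement of the layers consists of at most $n-3$ horizontal cylinders, called the \emph{cylinders of $S$}. They are the edges of a tree whose vertices are the layers.

\begin{lemma}\label{Lcoord}
The measure $\sigma$ is obtained as follows. Take Lebesgue measure on the edge lengths of the layers and on the twists of the cylinders, and sum over the allowed heights. Give a weight $2\theta$ to each pole, and a weight $e^{-hb}\delta(b-b')$ to a cylinder of height $h$ between faces of perimeters $b$ and $b'$.
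\end{lemma}

\begin{proof}
These are linear coordinates for $\sx$, so it is enough to count lattice points. Measure twists between zeros whenever possible. Then $\sx\in\Gamma$ if and only if lengths and twists between two zeros are in $\Z$, and those between a zero and a pole are in $\frac12\Z$. This gives a factor $2$ for each pole adjacent to a zero. It also gives a factor $2=2^2\int\delta(2\ell-b)\,d\ell$ for each segment layer.

It remains to check that the constraints $b=b'$ between layers with zeros contribute no index. In other words, the differences $b-b'$ must take all integer values as the lengths range over the lattice. In a layer with a zero, the perimeters can form any integer vector with even sum, since the dual graph is connected and has a cycle of length three. If the layer has a pole, they can form any integer vector. Root the tree of layers with zeros and solve the equations from the root outwards, fixing each parity with a face that leads to a child. A layer with no child has a pole or is adjacent to a segment layer, so its parity is free.
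\end{proof}

As a check, for $n=5$ the two possible shapes of the layer with a zero contribute $\frac{80}3\pi^4$ and $\frac{64}3\pi^4$, and $\mathsf m_5=48\pi^4$. The same rules give a finite weight to surfaces with four poles, which we add to $\sigma$ for convenience.

\subsection{The stretched layered sphere is close to the Masur--Veech sphere}

\begin{proposition}\label{Pround}
The measure $\bP_n$ has mass one. If $n\le e^{\sqrt t}$, we can couple $X\sim\bM_n$ and $S\sim\bP_n$ so that the following holds with probability at least $1-e^{-ct}$. There is a homeomorphism preserving the singular points which, for every $s\ge0$, is $(1+Ce^{-t/2})$-bi-Lipschitz from $g_sX$ to $g_{t+s}S$.
\end{proposition}

\begin{proof}
Set $k=2n-6$ and $\eta=e^{-t/2}$. For $v\in E$, let $\|v\|_X$ be the infimum of the sup norms of the bounded closed forms $\omega$ representing $v$. Let $B_X$ be the open ball of radius $\eta$ for this norm.

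For $v\in B_X$, replacing the vertical form $dy$ by $dy+\omega$, with $|\omega|<\eta$, defines a surface $X+iv$. It does not depend on $\omega$, because the periods are constant along a segment of representatives. The identity is $(1+C\eta)$-bi-Lipschitz from $g_sX$ to $g_s(X+iv)$ for all $s\ge0$. In particular, the norms of $X$ and $X+iv$ agree up to a factor $1+C\eta$.

Call $X$ good if $\area\le e^{t/100}$ and $\sys\ge e^{-t/100}$. By \eqref{Esys}, this has probability at least $1-e^{-ct}$. Delaunay triangles have circumradius at most $C(\sqrt{\area}+\area/\sys)$, see \cite{MS}. So their altitudes are at least $ce^{-t/25}$ if $X$ is good.

Given a class in $E$, round to integers its coordinates for a spanning tree of the Delaunay triangulation. We get an element of $\Gamma$, and the error is at most $Cn$ on every edge. Representing the error by a form that is constant on triangles, we see that $e^{-t}\Gamma$ has covering radius at most $e^{-0.9t}$ for $\|\cdot\|_X$. Hence the set
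\[
L_X=\{v\in B_X:\ \sy+v\in e^{-t}\Gamma\}
\]
has $(1+O(e^{-t/4}))\,e^{kt}\vol(B_X)$ elements.

Consider the measure on pairs $(X,X')$ given by
\[
\one_{X\text{ good}}\ \bM_n(dX)\ \frac{e^{-kt}}{\vol(B_X)}\sum_{v\in L_X}\delta_{X+iv}(dX').
\]
Its first marginal is $(1+O(e^{-t/4}))\one_{\text{good}}\bM_n$. The change of variables $(X,v)\mapsto(X+iv,-v)$ turns $e^{-kt}d\sx\,d\sy\otimes\text{(counting)}$ into $(g_t)_*\sigma_n\otimes dv$. Moreover, $\vol(B_X)$ and $e^{-\area}$ change by factors $1+O(e^{-t/4})$ from $X$ to $X'$, and $-v\in(1+C\eta)B_{X'}$. So the second marginal is at most $(1+O(e^{-t/4}))(g_t)_*\bP_n$. Letting $t\to\infty$ shows that $\bP_n$ has mass at least one.

Conversely, by Fatou's lemma and the action of $g_t$,
\[
\int e^{-\area}d\sigma_n\le\liminf_{\ve\to0}\ \ve^{2k}\!\!\sum_{\ve^2\Gamma\oplus i\Gamma}\!\!e^{-\area}=\liminf_{\ve\to0}\ \ve^{2k}\!\!\sum_{\ve\Gamma\oplus i\ve\Gamma}\!\!e^{-\area}=\mathsf m_n .
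\]
No mass escapes to infinity in the last Riemann sums, because none does for the finer lattice $\Gamma'$. So $\bP_n$ has mass one. Dividing our measure on pairs by $1+Ce^{-t/4}$ and completing it gives the coupling.
\end{proof}

\subsection{The central layer}

Let $w(db)$ be the total weight of the ways of filling a face of perimeter $b$ of an integer layer, where a pole counts as a face of perimeter $0$. Let $\Omega_1(b)$ and $\Omega_2(b,b')$ be the weights of integer layers with one and two unfilled faces. By Lemma \ref{Lcoord},
\begin{equation}\label{Ew}
w(db)=2\theta\,\delta_0(db)+w(b)\,db,\qquad w(b)=\frac{b}{e^b-1}\big(\Omega_1(b)+\theta^2e^{b/2}\big).
\end{equation}
The last term corresponds to cylinders that end on a half-integer layer.

Set $\Phi(r)=\int I(b,r)\,w(db)$. Formula \eqref{Ekon} and Lagrange inversion give
\begin{equation}\label{Eom}
\Omega_2(b,b')=\frac12\sum_{k\ge1}\frac1k[r^{k-1}]\,I(b,r)I(b',r)\Phi(r)^k=\frac12\int_0^\zeta I(b,r)I(b',r)\,dr,
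\end{equation}
where $\zeta\in(0,\infty]$ is the smallest solution of $\zeta=\Phi(\zeta)$.

A layer of a surface with $n$ poles is \emph{central} if each of its faces contains at most $n^{0.9}$ poles. For large $n$ there is at most one such layer, and it is an integer layer.

\begin{lemma}\label{Lbasic}
\begin{enumerate}
\item[(i)] We have $\zeta<1/4$. The contribution to $w(b)$ of fillings with $j$ poles is at most $Cj^{-5/2}(1+b)e^{-b/2}$.
\item[(ii)] Outside a set of $\sigma$-measure $Ce^{-cL}$, all cylinders have area at most $L$, and the tree of layers has diameter at most $L$.
\item[(iii)] With $\bP_n$-probability $1-O(n^{-1/3})$, there is a central layer and it has at least two poles.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The integral $\iint\Omega_2(b,b')w(b)w(b')\,db\,db'$ counts surfaces with two marked faces in one layer. It is finite by \eqref{Evol}, since $\sum n^2n^{-7/2}<\infty$. As $\Omega_2\ge\zeta/2$, we get $\Phi(\zeta)=\zeta<\infty$. The last term of \eqref{Ew} gives $\Phi(1/4)=\infty$, so $\zeta<1/4$.

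Let $\Omega_{1,j}$ be the part of $\Omega_1$ with $j$ poles. Counting surfaces with $j+2$ poles and a marked half-integer layer, we get
\begin{equation}\label{Ecap}
\int\Omega_{1,j}(b)\,\frac{b\,e^{b/2}}{e^b-1}\,db\le Cj^{-5/2}.
\end{equation}
By \eqref{Ekon}, $\Omega_{1,j}$ is nondecreasing. Hence $\Omega_{1,j}(b)\le Cj^{-5/2}e^{b/2}$, and (i) follows.

(ii) Let $a=\sqrt\zeta<1/2$. By \eqref{Eom}, $\Omega_2(b,b')\le Ce^{a(b+b')}$ and $\Omega_1(b)\le\int\Omega_2(b,b')w(db')\le Ce^{ab}$. So a marked cylinder of height $h\in\frac12\Z$ and circumference $b$ has weight at most $Cb\,e^{-(1-2a)hb}db$. Summing over $h$ and integrating over $hb>L$ gives the first bound.

The kernel $\Omega_2$ defines a symmetric Hilbert--Schmidt operator $\mathcal K$ on $L^2(b\,db/(e^b-1))$. Surfaces with a marked oriented path of $j$ cylinders between integer layers have weight $\langle\Omega_1,\mathcal K^{j-1}\Omega_1\rangle$. The sum over $j$ is finite, again by \eqref{Evol}. So the eigenvalues charged by $\Omega_1$ lie in $(-1,1)$. They accumulate only at $0$, so these weights decay exponentially in $j$.

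(iii) By \eqref{Ecap} and the bound after it, the expected number of cylinders with $j$ poles on one side is at most $Cn^{7/2}j^{-5/2}(n-j)^{-5/2}$. The sum over $n^{0.9}\le j\le n/2$ is $O(n^{-0.35})$. If there is no such cylinder, orient each cylinder towards its larger side. A sink of this orientation is a central layer.

By \eqref{Ekon}, layers with $k$ faces and poles, of which at most one is a pole, have total weight at most $Ck(1-2\theta/\zeta)^k$. A central layer has $k\ge n^{0.1}$, so it has two poles with very high probability.
\end{proof}

\subsection{Coding a layer by a labeled tree}\label{Stree}

We use a metric version of the Bouttier--Di Francesco--Guitter bijection \cite{BDG}. A hyperbolic analog is given in \cite{BMZ}.

Let $G$ be an integer layer with two distinct marked poles $\partial$ and $\rho$, and let $d$ be its length metric. The \emph{label} of $y\in G$ is $Z(y)=d(\rho,y)-d(\rho,\partial)$. For almost all edge lengths, the local maxima of $Z$ are the poles other than $\rho$ and some interior points of edges. Cutting $G$ at these interior points leaves the tree of geodesics to $\rho$.

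A \emph{tile} is either a face of $G$, seen as a flat disk with all its contents, or a pole of $G$ other than $\partial$ and $\rho$. Two tiles are adjacent if they share a local maximum. By planar duality this defines a plane tree $\TT$, which we root at the face incident to $\partial$. The \emph{entry} of a tile $v$ is the maximum it shares with its parent, or $\partial$ if $v$ is the root. Its label is written $Z_v$.

The \emph{contour} starts from $\partial$ and follows the boundary of the root tile. At the entry of each child, it inserts recursively the contour of that child. Write $Z_s$ for the label at time $s$, extended periodically. This is also the contour function of the tree of geodesics. So the surface is recovered from $\TT$ by gluing the times $s\le s'$ such that
\begin{equation}\label{Eglue}
Z_s=Z_{s'}=\inf\nolimits_{[s,s']}Z .
\end{equation}
Conversely, this gluing turns any tree of tiles with generic labels into a layer in which $Z-\min Z$ is the distance to a leaf. We also have
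\begin{equation}\label{Edcirc}
d(s,s')\le Z_s+Z_{s'}-2\inf\nolimits_{[s,s']}Z .
\end{equation}

Let $\P$ be the law of the Galton--Watson tree whose tiles are sampled as follows. With probability $2\theta/\zeta$, the tile is a pole. Otherwise, its perimeter $b$ and its number $j$ of children have density
\[
w(b)\,(b/2)^{2j}\,\zeta^{j-1}/j!^2 .
\]
Given $b$ and $j$, the lengths of the $j+1$ descending arcs of its boundary and those of the $j+1$ ascending arcs form two independent uniform splittings of $b/2$. The filling is sampled independently according to its weight, with a uniform rotation. The tree is finite almost surely, by minimality of $\zeta$. If the root is a pole, we let $G$ be a point.

\begin{proposition}\label{Ptree}
\begin{enumerate}
\item[(i)] The image of $\sigma$, summed over all choices of $(\partial,\rho)$, is the restriction of $2\theta^2\zeta\,\P$ to trees whose root is a face.
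\item[(ii)] Under $\bP_n$, on the event of Lemma \ref{Lbasic}(iii), choose $(\partial,\rho)$ uniformly in the central layer. The law of the resulting tree $\TT_n$ has a density with respect to $\P$, which is at most $Cn^{7/2}$. This density is a symmetric function of the numbers $n_v$ of poles in the tiles.
\item[(iii)] The offspring distribution is critical, and $b+j$ has an exponential moment.
\end{enumerate}
\end{proposition}

\begin{proof}
Take as coordinates the labels of the vertices and of the local maxima. The Jacobian from edge lengths is a factor $2$ for each interior maximum, that is, for each face other than the root. Each trivalent vertex, and also $\rho$, is a local minimum at exactly one corner. So these coordinates amount to the arc lengths of all tiles. For a face with $j$ children, their volume is $((b/2)^j/j!)^2\,d(b/2)$. Including the weights of $\partial$ and $\rho$, we get (i).

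By (i), the density in (ii) vanishes unless $\sum n_v=n-2$ and $\max n_v\le n^{0.9}$. It is then $2\theta^2\zeta\,n!/(\theta^n\mathsf m_n\,q(q-1))$, where $q=2+\#\{v:n_v=1\}$. Now use \eqref{Evol}.

The exponential moment comes from Lemma \ref{Lbasic}(i). Since $|\TT_n|\ge n^{0.1}/2$, part (ii) shows that the tail of $|\TT|$ under $\P$ is bounded below by a power. So the tree is not subcritical.
\end{proof}

\section{Technical tools}\label{Stools}

\subsection{Vertical segments visit few cylinders}

Say that two cylinders of $S$ \emph{see each other} if their interiors are joined by a vertical segment of length at most $e^{2t}$ that avoids the singular points.

\begin{proposition}\label{Pvis}
Outside a set of $\sigma$-measure $e^{-t^2}$, every cylinder has area at most $t^3$, has at most $t^3$ singular points on its boundary, and sees at most $t^{21}$ cylinders.
\end{proposition}

The idea is to cut the surface into vertical rectangles, as in Veech's zippered rectangles \cite{Vee}, and to sum over their heights. We first give the inequality that controls these sums. Call positive integers $k,k_1,k_2$ \emph{compatible} if their sum is odd and they satisfy the strict triangle inequalities.

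\begin{lemma}\label{Lsuper}
For every $s\in(0,1/4]$, there is a function $u$ with values in $(0,1)$ such that, for all $k\ge1$,
\begin{equation}\label{Esuper}
2\theta+\sum_{k_1,k_2\text{ compatible with }k}\frac{u(k_1)u(k_2)}{k_1k_2}\le u(k)-c\,s^4k^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
Set $u(y)=4\theta/(1+f(y))$, with $f(y)=\ve s^2y^{-s}$ and $\ve$ a small constant. The function $u(y)/y$ is the reciprocal of a concave function, hence is log-convex. So the summand is a convex function of $(k_1,k_2)$.

The compatible pairs are the centers of squares of area $2$ that tile the domain $\{|y_1-y_2|\le k\le y_1+y_2\}$. On this domain, the measure $dy_1dy_2/(y_1y_2)$ has mass $\pi^2/2$. After normalization, $\log(y_i/k)$ has the even density proportional to $\log\coth|\cdot/2|$. Hence $Q=(y_1/k)^{-s}+(y_2/k)^{-s}$ satisfies $\E Q\ge2+cs^2$ and $\E Q^2\le C$. By Jensen's inequality on each square, the sum in \eqref{Esuper} is at most
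\[
\frac{\pi^2}4(4\theta)^2\,\E\frac1{1+f(k)Q}\le2\theta\big(1-(2+cs^2)f(k)+Cf(k)^2\big).
\]
Since $u\ge4\theta(1-f)$ and $f(k)\le\ve s^2$, the result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pvis}]
By Lemma \ref{Lbasic}(ii), we may assume that the areas of the cylinders and the diameter of the tree of layers are at most $t^3$. Circumferences are then at most $2t^3$.

\emph{Step 1: rectangles.} Mark $m$ disjoint faces of integer layers. In each of them, cut along the horizontal circle at distance $1/2$ from the boundary, and remove the inner disk. By Lemma \ref{Lbasic}(i), the possible disks have total weight $e^{b/2}w(b)\le Ct^3$. Suppose that the remaining surface has a zero.

Almost surely there is no vertical saddle connection, so the vertical foliation of $S$ is minimal. The vertical rays from the singular points therefore cut the remaining surface into rectangles whose horizontal sides lie on the circles. These rectangles are the edges of a planar map with $m$ faces, whose vertices are the singular points. Their heights are positive integers. The rays from a zero have lengths in $\frac12+\Z$, so the three heights at a zero are compatible.

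The widths are coordinates for $\sx$. The lattice condition says that they are in $\Z$, or in $\frac12\Z$ for edges ending at a pole. The count in Lemma \ref{Lcoord} applies to surfaces with boundary as well. So the weight of the remaining surface is Lebesgue measure on the widths, times $e^{-\area}$, times $2\theta$ per pole. Integrating over the widths gives a weight $1/k$ to an edge of height $k$.

\emph{Step 2: singular points.} Take $m=1$ and a face of a layer with a zero. (The other boundaries of cylinders have only two singular points.) Every singular point on the boundary of this face has a ray of length $1/2$. It is thus a pole with $k=1$, or a zero with heights of the form $k_1,k_2,k_1+k_2-1$.

Give such vertices an extra weight $1+\ve$. This adds at most $C\ve\log(2k)/k$ to the left side of \eqref{Esuper}, which is absorbed by the last term if $s=1/4$ and $\ve$ is small. By induction on the height of the trees, the total weight of what lies beyond an edge of height $k$ is at most $u(k)\le1$. Root the tree at a zero of the above form, and note that $\sum1/(k_1k_2(k_1+k_2-1))<\infty$. So faces with more than $t^3/2$ singular points on their boundary have weight at most $Ct^3(1+\ve)^{-t^3/2}$.

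\emph{Step 3: faces joined by short rectangles.} Call an edge short if its height is at most $2e^{2t}$. We claim that the configurations in which the duals of the short edges connect all $m$ faces have total weight at most $(Ct^{14})^m$.

Choose $m-1$ short edges whose duals form a spanning tree, and cut each of them into two stubs. We get a plane tree, which we root at a stub. There are at most $4^m$ ways to pair the stubs again. Summing the weights $1/k$ over the heights of the cut edges gives at most $(Ct)^m$.

Now let $\Lambda_j(k)$ be the supremum, over sequences of $j$ short heights, of the weight of all trees beyond an edge of height $k$ whose stubs have these heights. Stubs have weight one here. The recursion for $\sum_j\ve^j\Lambda_j$ is bounded by the left side of \eqref{Esuper} plus
\[
2\ve\max_{k'\le2e^{2t}}\ \sum_{|k-k'|<k_1<k+k'}\frac1{k_1}+\ve^2\one_{k\le4e^{2t}}\ \le\ C\ve t\min(1,e^{2t}/k)\ \le\ C\ve t\,k^{-1/t}.
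\]
With $s=1/t$ and $\ve=ct^{-5}$, induction on the height gives $\sum_j\ve^j\Lambda_j\le u\le1$. Hence $\Lambda_{2m-3}\le(Ct^{10})^m$. Together with the weights of the disks, this proves the claim.

\emph{Step 4: conclusion.} The cylinders seen from a cylinder $\mathcal C$ form a subtree of the tree of layers. If there are more than $t^{21}$ of them, this subtree has at least $t^{17}$ leaves on one side of $\mathcal C$. Let $m=t^2$. Any $m-1$ of these leaves determine, together with $\mathcal C$, $m$ disjoint faces. The vertical segments from $\mathcal C$ to the chosen leaves cross only short rectangles, and they connect these faces. So the set of such surfaces has measure at most
\[
(Ct^{14})^m\binom{t^{17}}{m-1}^{-1}\le t^{15}(C/t)^m\le e^{-2t^2}.\qedhere
\]
\end{proof}

\subsection{Thin cylinders}\label{Sthin}

Let $X\sim\bM_n$, with flat distance $D$. A maximal flat cylinder of $X$, in any direction, is \emph{thin} if its circumference is at most $1$ and its height is larger than $2$. Thin cylinders cannot cross, so they are disjoint and there are at most $n$ of them. Let $\Theta$ be the set of their points at distance larger than $1$ from both ends. Let $D'$ be the pseudo-metric obtained by counting only the length of paths outside $\Theta$.

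\begin{lemma}\label{Lthin}
If $y,z$ are independent uniform points of $X$, then $\E\big[(D(y,z)-D'(y,z))\one_{\area\ge n}\big]\le C$.
\end{lemma}

\begin{proof}
Suppose that $y$ and $z$ are on the same side of a thin cylinder. A path between them pays at least $2$ to visit the part of $\Theta$ in this cylinder, so it does better to follow the boundary. For each other thin cylinder, of height $h$, replace the path between its first and last visits to this part by a segment of length at most $h+1$. So $D-D'$ is at most the sum of $h+1$ over these other cylinders.

Consider surfaces with a marked cylinder, of holonomy $\xi$, with $j$ and $n-j$ poles on its two sides. We use the usual surgery of \cite[Section 4]{AEZ2}. Choose the tree of arcs so that exactly one arc crosses the cylinder. Up to a bounded factor, the measure then splits as the product of $d^2\xi$, Lebesgue measure on the height and the twist, and measures $\mu_j^\xi$ and $\mu_{n-j}^\xi$ on the two sides.

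The side with $j$ poles has $2j-4$ complex coordinates. By $SL_2(\R)$-invariance and scaling, the mass $M_j=\int e^{-\area}d\mu^\xi_j$ does not depend on $\xi$, and the corresponding mean area is $2j-4$. Apply the splitting to surfaces with $j+2$ poles, which have at most $j+2$ thin cylinders. We get $\binom{j+2}2M_j\le Cj\,\mathsf m_{j+2}$, that is, $\theta^jM_j/j!\le Cj^{-5/2}$.

Let $a_0$ be the area of the cylinder, and $a_1,a_2$ those of its sides. On $\{\area\ge n\}$, the probability that $y,z$ are not on the same side is at most $2(a_0+a_1)(a_0+a_2)/n^2$. The expectation in the lemma is therefore at most
\[
Cn^{3/2}\sum_{j=2}^{n-2}j^{-3/2}(n-j)^{-3/2}\int_{|\xi|\le1}d^2\xi\int_0^\infty|\xi|\,h\,(1+|\xi|h)^2e^{-|\xi|h}dh\le C.\qedhere
\]
\end{proof}

\subsection{Estimates for labeled forests}\label{Sforest}

A \emph{random forest} is a finite sequence of independent trees of law $\P$, whose labels are shifted so that the roots have prescribed labels in $[-t^2,0]$. Statements about random forests or trees are meant for every choice of these labels.

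The \emph{depth} $h(v)$ of a tile is the maximum of $-Z_{v'}$ over the ancestors $v'$ of $v$, including $v$. The tiles of depth at least $r$ form a forest $F_r$, with $W_r$ trees. Let $\FF_r$ be the $\sigma$-field generated by the other tiles.

A tile is \emph{large} if its perimeter exceeds $t^2$. Since $\P(|\TT|>L)\le CL^{-1/2}$, a tree has a large tile with probability at most $e^{-ct^2}$. Here and in Section \ref{Sfpp}, our statements are nontrivial only for forests with $e^{O(t)}$ trees, and they involve probabilities of order at least $e^{-O(t)}$. We therefore discard the event that there is a large tile, without further mention. With this convention, we have the \emph{branching property}: given $\FF_r$, the forest $F_r$, with labels raised by $r$, is a random forest.

\begin{lemma}\label{Lbrw}
Let $r\ge t^3$, and consider a single random tree.
\begin{enumerate}
\item[(i)] $cr^{-2}\le\P(W_r>0)\le Cr^{-2}$.
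\item[(ii)] $\P\big(W_r=0,\ \#\{v:Z_v\le r\}\ge Lr^4\big)\le e^{-cL}$.
\item[(iii)] $\E W_r=1$. For a forest of $W\ge r^2$ trees, $\E[W_r^{5/4}]\le CW^{5/4}$.
\item[(iv)] If $t^{50}\le r\le e^t$, changing the root label changes the law of $F_r$ by at most $r^{-2.2}$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(Y_j)$ be the label increments from a tile to its children. The many-to-one formula involves a random walk $(\xi_k)$ whose step is symmetric, has a density and has exponential moments. Let $\tau$ be its first passage time below $-r$.

Set $f(z)=\ve r^{-2}e^{-z/r}$ and $u(z)=(1-f(z))\one_{z>-r}\le e^{-f(z)}$. For $z>-r$ and small $\ve$,
\[
\E\prod\nolimits_ju(z+Y_j)\le1-(1+cr^{-2})f(z)+Cf(z)^2\le u(z)\exp(-c'r^{-4}\one_{z\le r}).
\]
By induction on the height, $\E[\exp(c'r^{-4}\#\{v:Z_v\le r\})\one_{W_r=0}]\le1-\ve r^{-2}$. This gives (ii) and the lower bound in (i).

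For the upper bound, we use a recursion in the style of \cite{KN}. Let $\pi(r)=\P(W_r>0)$ for root label $0$, and $k=\ve r^2$. The tree has height larger than $k$ with probability at most $C/k$. Hence
\[
\pi(3r)\le C/k+k\,\P(\xi_1<-r)+\P(\tau\le k)\,\pi(r)\le C'r^{-2}+\pi(r)/18
\]
for small $\ve$. So $r^2\pi(r)$ is bounded.

Next, $\E W_r=\P(\tau<\infty)=1$. The roots of $F_r$ of generation larger than $k$ have mean number $\P(\tau>k)\le Cr/\sqrt k$. The number of the other roots has second moment at most $Ck$, as one sees by summing over last common ancestors. Taking $k=(rL)^{2/3}$ gives $\P(W_r\ge L)\le Cr^{2/3}L^{-4/3}$. Together with Markov's inequality, this gives $\E[W_r^{5/4}]\le Cr^{1/2}$. The von Bahr--Esseen inequality completes (iii).

For (iv), let $\mathcal A$ be a set of nonempty forests, and let $\phi(z)$ be the probability that $F_r\in\mathcal A$ for root label $z$. Take $k=\sqrt r$, so that labels stay above $-r/2$ up to generation $k$. The mean number of pairs of tiles of generation $k$ that both have descendants in $F_r$ is at most $Ckr^{-4}$. Hence $\phi(z)=\E\,\phi(z+\xi_k)+O(kr^{-4})$. The laws of $z+\xi_k$ and $\xi_k$ are at total variation distance at most $Ct^2/\sqrt k$, because the step has a density. Since $\phi\le Cr^{-2}$ above $-r/2$, we get $|\phi(z)-\phi(0)|\le Ct^2r^{-9/4}$.
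\end{proof}

\section{Main results for the first-passage percolation distance on a layer}\label{Sfpp}

In this section, $N=e^{\sqrt t}$ and $\gamma=10^{-5}$. The scales $r$ and $Kr$ in the properties $\sV$ and $\sH$ below lie in $[t^{50},N]$.

\subsection{Chains, crossings and walls}

Concatenate the contours of the trees of a forest. A \emph{position} is a pair consisting of a tile and a time at which the contour is on this tile. Two positions are \emph{glued} if their times satisfy \eqref{Eglue}. A \emph{chain} is a finite sequence of positions in which consecutive terms are glued or lie on the same tile. A step of the first kind is free. A step of the second kind costs the minimum of $t^{25}$ and the flat distance inside the tile stretched by $g_t$.

For the layer $G$ coded by $\TT$, we use chains in the periodic forest of copies of $\TT$. For $y,z\in G$, let $\Delta(y,z)$ be the infimum of the costs of chains from $y$ to $z$. It is at most the flat distance in $g_tS$. Our goal is the following result.

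\begin{theorem}\label{Tfpp}
There are numbers $c_t\in[t^{-C},t^C]$ such that, on $\{|\TT|\le N\}$ and outside an event of $\P$-probability $e^{-t/5}$,
\[
|\Delta(y,z)-c_t\,d(y,z)|\le c_t\big(t^{-\gamma/2}d(y,z)+e^{t^{1/3}}\big)\qquad\text{for all }y,z\in G .
\]
\end{theorem}

The proof is completed in Section \ref{Sproof}. Here is an outline. Suppose that $\Delta\le\beta d$ above some scale. If bands at a slightly larger scale can be crossed at a rate lower than $\beta$ with a probability that is not too small, then $\beta$ can be improved. Otherwise, a lower bound close to $\beta$ holds at this scale, and it propagates to all larger ones. The first case cannot occur too often, since $\beta$ remains between two powers of $t$.

\paragraph{Crossings.}
Suppose that positions of label $Z$ on tiles $v$ and $v'$ are glued. Between them, the contour visits the entry of every ancestor of $v$ that is not an ancestor of $v'$. Hence
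\begin{equation}\label{Edepth}
h(v)\le\max(h(v'),-Z)\le h(v')+t^2 ,
\end{equation}
and $Z\le-h(v)$ if the two tiles are in different trees.

A chain that uses only tiles of a subforest is a chain of that subforest. Conversely, consider a chain in a sequence of consecutive trees of $F_r$ that uses only tiles of depth at least $r+2t^2$. It is a chain of the original forest, because the contour outside $F_r$ stays above $-r-t^2$.

A \emph{crossing of $[a,b]$} is a chain whose tiles have depths in $[a,b)$, which starts at a label at most $-a$ on a tile of depth at most $a+t^2$, and which ends at a label at most $-b$. By \eqref{Edepth}, a chain from depth less than $a$ to depth at least $b$ contains such a crossing. Crossings of $[a,b]$ and their costs are $\FF_{b+t^2}$-measurable. We define the property

\medskip
\noindent$\sV(r,\alpha,p)$: a random forest of $W$ trees has a crossing of $[r,2r]$ of cost at most $\alpha r$ with probability at most $p\max(1,W/r^2)$.
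\medskip

\noindent Adding trees at the end of a forest destroys no chain. So it is enough to check this for $r^2\le W\le r^2/p$.

\paragraph{Walls.}
The \emph{left boundary} of a tree is the set of positions at which $Z$ equals its past minimum along the contour of this tree. The \emph{right boundary} is defined in the same way with the future minimum. A tree is an \emph{$(r,f)$-wall} if it reaches depth $4r$, and if every chain in it that joins the two boundaries and has depths in $[r,3r)$ costs at least $f$.

A chain with depths in $[r,3r)$ cannot jump over a wall. It can enter or leave a wall only through the boundary on the corresponding side. So it pays $f$ for each wall that it passes. Fix $\kappa>0$ such that $\P(W_{5r}>0)\ge4\kappa r^{-2}$ for all large $r$, and define

\medskip
\noindent$\sH(r,f)$: a random tree is an $(r,f)$-wall with probability at least $\kappa r^{-2}$.

\subsection{From one scale to the next}

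Let $K\ge t^\gamma$ be an integer, and set $R=Kr$.

\begin{lemma}\label{Lmany}
Consider a property that a random tree has with probability at least $\kappa r^{-2}$. With probability at least $2\kappa R^{-2}$, a random tree reaches depth $5R$ and, for each $K-1\le i\le3K$, at least $K^{3/2}$ trees of $F_{ir}$ have this property.
\end{lemma}

\begin{proof}
The tree reaches depth $5R$ with probability at least $4\kappa R^{-2}$. Stop at the first $i$ in the given range with $0<W_{ir}<\ve R^2$. By Lemma \ref{Lbrw}(i), the probability that such an $i$ exists and that depth $5R$ is then reached is at most $CR^{-2}\cdot C\ve$. This is at most $\kappa R^{-2}$ for small $\ve$.

For each $i$, the event $W_{ir}\ge\ve R^2$ has probability at most $(\ve R^2)^{-1}$. Given this event, fewer than $K^{3/2}$ trees have the property with probability at most $e^{-cK^2}$. It remains to sum over $i$.
\end{proof}

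\begin{proposition}\label{Pstep}
Assume $\sV(r,\alpha,p)$, with $e^{-t}\le p\le K^{-1000}$.
\begin{enumerate}
\item[(i)] $\sH(r,f)$ implies $\sH(R,\min(\alpha r,K^{3/2}f))$.
\item[(ii)] $\sH(R,\alpha r)$ implies $\sV(R,(1-5/K)\alpha,p^{1.05})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_i$ be the event that $F_{ir}$ has a crossing of $[(i+1)r,(i+2)r]$ of cost at most $\alpha r$. It is $\FF_{(i+3)r}$-measurable, and $\P(B_i\mid\FF_{ir})\le p\max(1,W_{ir}/r^2)\one_{W_{ir}>0}$.

(i) This is the argument of \cite{CHN,Leh}. Apply Lemma \ref{Lmany} to $(r,f)$-walls. For a single tree, $\sum_{i=K}^{3K}\P(B_i)\le CK^3pR^{-2}\le\kappa R^{-2}$. Suppose that the event of the lemma holds and that none of these $B_i$ does.

Take a chain between the two boundaries, with depths in $[R,3R)$. Choose $i$ so that its smallest depth lies in $[(i+1)r,(i+2)r)$. If it reaches depth $(i+3)r$, it costs more than $\alpha r$, because $B_{i+1}$ fails. Otherwise it passes all the walls of $F_{ir}$, and it costs at least $K^{3/2}f$.

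(ii) Let $M=p^{-1/100}$, and first consider $2MR^2$ trees. A crossing of $[R,2R]$ contains disjoint crossings of the bands $[(i+1)r,(i+2)r]$, for $K\le i\le2K-3$. If its cost is at most $(K-5)\alpha r$, then four of these $B_i$ occur. So $B_i\cap B_j$ occurs for some $j\ge i+3$. With $L=p^{-8/9}$, Lemma \ref{Lbrw}(iii) gives
\[
\P(B_i\cap B_j)\le\P(W_{jr}>Lr^2)+pL\,\P(B_i)\le C(MK^2)^{5/4}p^{10/9}.
\]
The sum over $i$ and $j$ is at most $Cp^{1.09}$.

For a general forest, group the trees into blocks of $MR^2$. A full block has $K$ walls with parameters $(R,\alpha r)$, except with probability $e^{-cM}\le p^2$. If all full blocks do, a crossing of cost less than $K\alpha r$ stays within two consecutive blocks. We conclude by a union bound.
\end{proof}

Iterating the proposition gives the following criterion.

\begin{corollary}\label{Ccrit}
Let $t^\gamma\le K\le t$, and assume $\sV(r,\alpha,K^{-1000})$ and $\sH(r,\alpha r/K)$. Set $r_j=K^jr$ and $\alpha_j=(1-5/K)^j\alpha$. As long as $r_j\le N$, the property $\sH(r_j,\alpha_jr_j/K)$ holds. If moreover $j\ge C\log t$, so does $\sV(r_j,\alpha_j,e^{-t})$.
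\end{corollary}

\subsection{The first scale}

The next lemma is the only place in this section where the flat geometry of the tiles is used.

\begin{lemma}\label{Lcheap}
For every $A$ there is $A'$ such that, with $\P$-probability at least $1-t^{-A}$, every chain of cost at most $\delta=t^{-A'}$ uses at most $t^{22}$ tiles of $\TT$.
\end{lemma}

\begin{proof}
By Proposition \ref{Ptree}(i), the law of the surface under $\P$ is at most $Cn^2\sigma$ on surfaces with $n$ poles. So we may assume that $5\le n\le t^{2A+2}$, the cases with fewer poles being trivial. We may also assume that the conclusion of Proposition \ref{Pvis} holds. By Proposition \ref{Pround} and \eqref{Esys}, for large $A'$ we may finally assume that $\sys(g_tS)\ge10\delta$.

The chain stays in a flat ball of radius $\delta$ of $g_tS$. This ball lies in an immersed square with horizontal and vertical sides, or in an embedded cone around one singular point. A cylinder whose closure meets the ball meets the vertical axis of the square, or one of the at most three vertical rays of the cone. So the ball meets the boundaries of at most $3t^{21}$ faces of $G$, and it contains at most one pole.
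\end{proof}

\begin{lemma}\label{Lbase}
Let $r_0=t^{6000}$. There is $\alpha_0\ge t^{-C}$ such that $\sV(r_0,\alpha_0,t^{-1000})$ and $\sH(r_0,\alpha_0r_0)$ hold.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Lcheap} with $A=15000$, and set $\alpha_0=\delta/r_0$.

Let $r_0^2\le W\le t^{1000}r_0^2$ and $\ell=C\sqrt W$. As in the proof of Lemma \ref{Lmany}, $\P(W_\ell\ge W)\ge c/W$ if $C$ is large. A crossing of $[\ell+r_0,\ell+2r_0]$ in the first $W$ trees of $F_\ell$ is a chain of $\TT$. By \eqref{Edepth}, it uses more than $t^{22}$ tiles. So for some choice of the $W$ root labels, a crossing of $[r_0,2r_0]$ of cost at most $\delta$ has probability at most $CWt^{-A}$. This event depends only on $F_{r_0/2}$. By Lemma \ref{Lbrw}(iv), changing the root labels adds at most $CWr_0^{-2.2}$ to its probability. This proves the first property.

For the second one, apply Lemma \ref{Lmany} with $r=t^{50}$ and $R=r_0$, to the property of reaching depth $5r$. On the event of Lemma \ref{Lcheap}, the depth varies by at most $t^{24}<r$ along a chain of cost at most $\delta$. If such a chain joined the two boundaries with depths in $[R,3R)$, it would meet all the trees of some $F_{ir}$ that have the property. There are more than $t^{22}$ of them, which is a contradiction.
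\end{proof}

\subsection{Distances between two arbitrary points}

We begin with three remarks about $\TT$ under $\P$.

\begin{enumerate}
\item[(a)] Given the surface and the layer, $(\partial,\rho)$ is a uniform pair of poles of $G$. Moreover $d$, $\Delta$ and $|\TT|$ do not depend on this pair. So on $\{|\TT|\le N\}$, a bound for $(\partial,\rho)$ extends to all pairs of poles, and its failure probability is multiplied by at most $(N+2)^2$.
\item[(b)] On $\{|\TT|\le N\}$, except with probability $e^{-ct^2}$, each point of $G$ is within $d$-distance $t^5$ and $\Delta$-distance $t^{28}$ of a pole. Indeed, by the many-to-one formula, each tile is within $t^2$ generations of the root or of an ancestor that has a pole as a child.
\item[(c)] Call $i\ge1$ \emph{wide} if $W_{ir}>3t^2r^2$, and \emph{narrow} if $0<W_{ir}\le3t^2r^2$. Except with probability $e^{-t^2}$, at most $t^4$ indices are narrow. Indeed, by Lemma \ref{Lbrw}(i), after a narrow index the forest dies out within $Ct$ more indices with conditional probability at least $1/2$.
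\end{enumerate}

\begin{lemma}\label{Llower}
Assume $\sV(r,\alpha,e^{-t})$ and $\sH(r,\alpha r/t)$. On $\{|\TT|\le N\}$, except with probability $e^{-t/4}$, we have $\Delta(y,z)\ge\alpha(d(y,z)-t^5r)$ for all poles $y,z$ of $G$.
\end{lemma}

\begin{proof}
Except with probability $Ce^{-t}$, the forest $F_{ir}$ is empty for $i>e^{t/2}$. For each wide $i$, split the cyclically ordered forest $F_{ir}$ into at least three blocks, each having between $t^2r^2$ and $2t^2r^2$ trees. Recall that $\E W_{ir}=1$. So, except with probability $Ce^{-t/2}$, every block has $t$ walls, and no two consecutive blocks contain a crossing of $[(i+1)r,(i+2)r]$ of cost at most $\alpha r$.

A chain from $\partial$ to $\rho$ then pays at least $\alpha r$ for each wide $i$ with $(i+2)r\le d(\partial,\rho)-t^2$. We conclude by (c) and (a).
\end{proof}

For upper bounds, we define the property

\medskip
\noindent$\sU(r,\beta,q)$: on $\{|\TT|\le N\}$, except with probability $q$, we have $\Delta(y,z)\le\beta(d(y,z)+r)$ for all $y,z\in G$.

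\begin{lemma}\label{Lupper}
The property $\sU(1,t^{49},e^{-t})$ holds.
\end{lemma}

\begin{proof}
The geodesic from $\partial$ to $\rho$ meets only tiles with $Z_v\le t^2$. If $d(\partial,\rho)<4t^5$, Lemma \ref{Lbrw}(ii) bounds their number by $t^{23}$, except with probability $e^{-t^2}$. Then $\Delta(\partial,\rho)\le t^{48}$. By (a), the same holds for all pairs of poles at distance less than $4t^5$. Now cut any geodesic into pieces of length at most $t^5$ and use (b).
\end{proof}

\begin{proposition}\label{Pimprove}
Let $K=\lceil t^\gamma\rceil$, $p=K^{-1000}$ and $\min(r,\beta r)\ge t^{100}$. Suppose that $\sU(r/t,\beta,q)$ holds with $q\ge e^{-t}$, and that $\sV(r,(1-1/K)\beta,p)$ fails. Then $\sU(t^7r,(1-p^8)\beta,4N^2q)$ holds.
\end{proposition}

\begin{proof}
\emph{Step 1: a shortcut near a prescribed place.} Call \emph{shortcut} a crossing of $[r/t,r-r/t]$ of cost at most $(1-1/K)\beta r$. A crossing of $[r,2r]$ with at most this cost contains a shortcut of $F_r$. By the branching property and $\E W_r=1$, there is a random forest with $W$ trees, where $r^2\le W\le3r^2/p$, that has a shortcut with probability at least $pW/(3r^2)$.

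Split this forest into groups of $g=p^5r^2$ consecutive trees. Call a group bad if it contains two trees of $F_{2r/t}$ with a label below $-r/(10K)$. By Lemma \ref{Lbrw}(i) and (iii), and since $\min(1,x^2)\le x^{5/4}$, this has probability at most $C(gK^2/r^2)^{5/4}$. So there is a bad group with probability at most $pW/(6r^2)$.

A shortcut starts outside $F_{2r/t}$. If no group is bad, the labels therefore stay at least $-r/(10K)$ between its starting time and one of the two ends of its group. There are at most $3W/g$ such ends. Hence there is a deterministic $j\in\{0,\dots,W\}$ such that the following event has probability at least $p^6/18$:
\begin{quote}
$\mathcal E$: there is a shortcut such that $Z\ge-r/(10K)$ between its starting time and the gap that follows the first $j$ trees.
\end{quote}
The event $\mathcal E$ depends only on the subforests $F_{r/(2t)}$ of the $W$ trees. By Lemma \ref{Lbrw}(iv), it has probability at least $p^7$ for \emph{every} choice of root labels.

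\emph{Step 2: a path to $\rho$.} We now work in $\TT$. We construct $\FF_{ir}$-measurable positions $y_i$ of label $-ir$, on tiles of depth less than $ir$, for as long as this label is attained. Let $y_1$ be the first position of label $-r$.

The position $y_i$ lies in a gap of the cyclically ordered forest $F_{ir}$. If $i$ is wide, consider the $j$ trees before this gap and the $W-j$ trees after it. Call $i$ \emph{successful} if they satisfy $\mathcal E$. In this case choose a shortcut as in $\mathcal E$, and let $y_{i+1}$ be the first position of label $-(i+1)r$ after its end. In all other cases, let $y_{i+1}$ be the first such position after $y_i$.

Suppose that the bound in $\sU(r/t,\beta,q)$ holds. By \eqref{Edcirc}, we have $\Delta(y_i,y_{i+1})\le(1+1/t)\beta r$ if $i$ is not successful. If $i$ is successful,
\[
\Delta(y_i,y_{i+1})\le\beta\Big(\frac r{5K}+\frac rt\Big)+\Big(1-\frac1K\Big)\beta r+\frac{2\beta r}t\le\Big(1-\frac1{2K}\Big)\beta r .
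\]
Given the past, each wide index is successful with probability at least $p^7$. Let $s_k$ be the number of successes among the first $k$ wide indices. Then $\exp(p^7k/2-s_k)$, stopped at the last wide index, is a supermartingale. So $s_k\ge p^7k/2-t^3$ up to that index, except with probability $e^{-t^3}$.

Using (c) and $p^7/K\gg p^8\gg1/t$, we get $\Delta(\partial,\rho)\le(1-p^8)\beta\,(d(\partial,\rho)+t^6r)$. We conclude by (a) and (b).
\end{proof}

\subsection{Proof of Theorem \ref{Tfpp}}\label{Sproof}

\emph{A rough lower bound.} Apply Corollary \ref{Ccrit} with $K=t$, starting from Lemma \ref{Lbase}. With $r_j=t^jr_0$, we get $\sH(r_j,\alpha_0r_j/(2t))$ for all $j\le t^{2/5}$. Moreover, Lemma \ref{Llower} applies with $\alpha=\alpha_0/2$ at some scale $e^{O(\log^2t)}$.

The event $\{d(\partial,\rho)\ge e^{t^{0.4}},\ |\TT|\le N\}$ has probability at least $ce^{-2t^{0.4}}$. On this event we can compare upper and lower bounds. It follows that
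\begin{equation}\label{Efloor}
\sU(r,\beta,q)\text{ with }r\le e^{t^{0.3}}\text{ and }q\le e^{-t/2}\quad\Longrightarrow\quad\beta\ge\alpha_0/4 .
\end{equation}

\emph{Finding a good scale.} Let $K$ and $p$ be as in Proposition \ref{Pimprove}. Fix a constant $J$ such that $K^{J/2}\alpha_0\ge2t^{50}$. Starting from Lemma \ref{Lupper}, we repeat the following step.

Given $\sU(r,\beta,q)$, take the first $r_j\ge tr$ such that $\alpha_0r_j\ge4t^{100}$, and set $\alpha=(1-1/K)\beta$. If $\sV(K^ir_j,\alpha,p)$ holds for all $0\le i\le J$, we stop. Otherwise, we apply Proposition \ref{Pimprove} at a scale where it fails.

Each step multiplies $r$ by at most $t^C$, $q$ by $4N^2$, and $\beta$ by $1-p^8\le1-t^{-0.1}$. During the first $t^{1/4}$ steps we keep $r\le e^{t^{0.3}}$ and $q\le e^{-t/2}$. After that many steps $\beta$ would violate \eqref{Efloor}, so the procedure stops earlier. We let $c_t$ be the final value of $\beta$.

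\emph{The matching lower bound.} Apply Proposition \ref{Pstep}(i) $J$ times, starting from $\sH(r_j,\alpha_0r_j/(2t))$. Each time, the ratio of $f$ to the scale is multiplied by $K^{1/2}$, until it reaches $\alpha/K$. By the choice of $J$, we get $\sH(r',\alpha r'/K)$ for $r'=K^Jr_j$.

So Corollary \ref{Ccrit} applies at scale $r'$. After $O(\log t)$ steps, the assumptions of Lemma \ref{Llower} hold, with the constant $(1-O(K^{-1}\log t))c_t$ and at a scale at most $e^{2t^{0.3}}$. By (b), the resulting bound extends from poles to all points. Together with $\sU(r,c_t,q)$, this proves the theorem. \qed

\section{Main results for flat spheres}\label{Smain}

\subsection{The scaling limit of the central layer}

Let $S\sim\bP_n$, with central layer $G$ and tree $\TT_n$. For $y\in S$, let $\bar y\in G$ be the entry of a tile that contains $y$.

\begin{proposition}\label{Plimit}
Let $y_1,y_2,\dots$ be independent uniform points of $S$. There is a constant $\mathbf a>0$ such that the array $(\mathbf a\,n^{-1/4}d(\bar y_i,\bar y_j))_{i,j}$ converges in distribution to the array of distances between independent uniform points of $\mathbf m_\infty$. With probability $1-O(n^{-c})$, the tile containing $y_1$ has at most $n^{0.01}$ poles.
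\end{proposition}

\begin{proof}
Call an event negligible if its probability is smaller than any negative power of $n$. By Proposition \ref{Ptree}(ii), an event that is negligible under $\P$ is negligible for $\TT_n$. We discard such events freely.

\emph{Masses.} List the tiles $v_1,\dots,v_m$ in lexicographic order, where $m\le n$. Under $\P$, they are the first terms of an i.i.d.\ sequence, and $\P(n_v=j)\le Cj^{-5/2}$ by Lemma \ref{Lbasic}(i). In $\TT_n$ we have $n_v\le n^{0.9}$, and $\area(v)\le n_v\log^2n$ by Lemma \ref{Lbasic}(ii). Bernstein's inequality for the truncated variables gives the following facts.
\begin{itemize}
\item The ratio $m/n$ tends to a positive constant.
\item Uniformly in $k$, the first $k$ tiles carry a fraction $k/m+o(1)$ of the area and of the poles of $G$.
\item The tiles with $n_v>n^{0.01}$ carry a fraction $O(n^{-c})$ of the area.
\end{itemize}

\emph{The shape of the tree.} The empirical offspring distribution converges, together with its moments. Given this distribution, the shape of $\TT_n$ is uniform, by the symmetry in Proposition \ref{Ptree}(ii). By \cite{BM}, the height function divided by $\sqrt m$ converges to a multiple of $\mathbf e$.

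By \cite{MM}, outside a negligible event the height function is within $n^{1/3}$ of a multiple of the \L ukasiewicz path. This path is a cyclic shift of a bridge with exchangeable increments. By Hoeffding's comparison with sampling with replacement and Kolmogorov's criterion, its rescaled $0.4$-H\"older norm is tight. So the tree distance between $v_i$ and $v_j$ is at most
\begin{equation}\label{Eholder}
L_n\sqrt m\,(|i-j|/m)^{0.4}+5n^{1/3},\qquad\text{where }(L_n)\text{ is tight}.
\end{equation}

\emph{The labels.} Condition on the shape and on the perimeters. The label increments then have the same law as under $\P$. They are independent for different tiles, centered, and bounded by the perimeters, which are at most $\log^2n$. By the many-to-one formula, outside a negligible event, the following holds along every ancestral segment of length $k\ge1$.
\begin{itemize}
\item The conditional variances of the increments sum to $k\operatorname{Var}(\xi_1)+O(n^{0.01}\sqrt k)$.
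\item The squared perimeters sum to at most $Ck+n^{1/3}$.
\item The label varies by at most $\sqrt k\log^3n$.
\end{itemize}
The first point and Lindeberg's theorem give the finite-dimensional convergence of $m^{-1/4}Z$ to a multiple of $\mathcal Z$, jointly with the height function. By the second point and \eqref{Eholder}, the conditional $20$th moment of $m^{-1/4}(Z_{v_i}-Z_{v_j})$ is at most $C(1+L_n)^{10}(|i-j|/m)^4$ when $|i-j|\ge m^{0.9}$. By the third point, increments over shorter intervals are uniformly $o(m^{1/4})$. So the convergence is uniform. It also holds when tiles are listed in the contour order of the tree, since the height is $o(m)$.

\emph{The distances.} We use Le Gall's re-rooting argument \cite[Section 8.3]{LG}. By \eqref{Edcirc}, the rescaled distances between entries of tiles, listed in contour order, are tight. Any subsequential limit $\tilde D$ satisfies the two conditions that define $D^*$. Hence $\tilde D\le D^*$.

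If $y,z$ are independent uniform poles of $G$, then $d(y,z)$ has the law of $d(y,\rho)=Z(y)-\min Z$. By \eqref{Ereroot}, $\tilde D(U,U')$ has the law of $D^*(U,U')$. So $\tilde D=D^*$. The result follows, because the area is asymptotically uniform along the contour order.
\end{proof}

\subsection{Distance between two uniform points of a flat sphere}

\begin{proposition}\label{Ptwo}
Let $\log^2n\le t\le3\log^2n$. Suppose that $X\sim\bM_n$ and $S\sim\bP_n$ are coupled so that, with probability $1-O(1/n)$, $X$ is identified with $g_tS$ by a $(1+1/n)$-bi-Lipschitz map preserving the singular points. If $y,z$ are independent uniform points of $X$, then with probability $1-O(n^{-c})$,
\[
|D(y,z)-c_t\,d(\bar y,\bar z)|\le c_t\big(2t^{-\gamma/2}d(\bar y,\bar z)+n^{1/5}\big).
\]
\end{proposition}

\begin{proof}
The two area measures agree up to a factor $1+O(1/n)$, so we may treat $y,z$ as uniform points of $S$. We may also assume that the conclusion of Proposition \ref{Pvis} holds.

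We first show that every closed cylinder $\mathcal C$ of $S$ has $D'$-diameter at most $Ct^{24}$. Let $x\in\mathcal C$. Consider the largest open square centered at $x$, with horizontal and vertical sides and half-side at most $3$, that is immersed in $g_tS$ away from the singular points. Its closure lies in the closed cylinders seen from $\mathcal C$. These have total area at most $t^{24}$, and they contain at most $t^{24}$ singular points.

If the half-side is less than $3$, then $x$ is within distance $5$ of one of these singular points. Otherwise, the disk of radius $2$ around $x$ is immersed in $X$. Suppose that two points of the concentric disk of radius $1/2$ have the same image. They cannot be related by a half-turn, whose center would be singular. So they are related by a translation of length at most $1$, and $x\in\Theta$.

Thus each point of $\mathcal C\setminus\Theta$ is close to one of $t^{24}$ points, or is the center of an embedded disk of radius $1/2$ in a set of area at most $2t^{24}$. So $\mathcal C\setminus\Theta$ is covered by $Ct^{24}$ balls of radius $5$. A path in $\mathcal C$ can be shortened so that it uses each ball once, which proves the claim.

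The boundary of a face of $G$ lies in a single closed cylinder. Therefore $D'\le(1+1/n)\Delta$ on $G$. A tile with $n_v$ poles has at most $n_v$ cylinders. So $D'(y,\bar y)\le n^{0.02}$ with probability $1-O(n^{-c})$, by Proposition \ref{Plimit}. With Lemma \ref{Lthin}, we get
\[
D(y,z)\le(1+1/n)\,\Delta(\bar y,\bar z)+n^{0.1}
\]
with probability $1-O(n^{-c})$. Conversely, following a flat geodesic from $y$ to $z$ gives
\[
\Delta(\bar y,\bar z)\le(1+1/n)\,D(y,z)+2t^{25}.
\]
Finally, Theorem \ref{Tfpp} applies to $\TT_n$ except with probability $Cn^{7/2}e^{-t/5}$. Since $c_t\ge t^{-C}$ and $e^{t^{1/3}}=n^{o(1)}$, the result follows.
\end{proof}

\subsection{Proofs of Theorems \ref{Th1} and \ref{Th2}}

\begin{lemma}\label{Lconst}
As $t\to\infty$, $c_t$ converges to a limit $c_\infty\in(0,\infty)$.
\end{lemma}

\begin{proof}
Let $t'\in[t,2t]$ and $n=\lfloor e^{\sqrt t}\rfloor$. Set $Y_n=n^{-1/4}d(\bar y,\bar z)$ and $\psi(\lambda)=\E\min(1,\lambda Y_n)$. The laws of $Y_n$ and $D(y,z)$ depend only on $n$. Suppose that $c_{t'}\le c_t$, the other case being symmetric. Propositions \ref{Pround} and \ref{Ptwo}, applied with $t$ and then with $t'$, give
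\[
\E\min\Big(1,\frac{D(y,z)}{c_t\,n^{1/4}}\Big)=\psi(1)+O(t^{-\gamma/2})=\psi(c_{t'}/c_t)+O(t^{-\gamma/2}).
\]
By Proposition \ref{Plimit}, $\psi(1)-\psi(\lambda)\ge(1-\lambda)\E[Y_n\one_{Y_n\le1}]\ge c(1-\lambda)$ for $\lambda\le1$. Hence $c_{t'}/c_t=1+O(t^{-\gamma/2})$. These errors are summable along powers of $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Take $t=\log^2n$. By Propositions \ref{Pround}, \ref{Plimit} and \ref{Ptwo} and Lemma \ref{Lconst}, the distances $\mathbf a\,c_\infty^{-1}n^{-1/4}D$ between independent uniform points of $X\sim\bM_n$ converge jointly to those of the Brownian sphere. Since $D_n=D/\sqrt{\area}$ and $\area/(2n)\to1$ in probability, the theorem holds with $\mathbf c=\sqrt2\,\mathbf a/c_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Rotations preserve $\bM_n$ and act by isometries. By the singular value decomposition, we may thus assume that $A_n=g_s$ with $0\le s\le\log^2n$. Couple $X$ and $S$ by Proposition \ref{Pround}, with $t=\log^2n$. Then Proposition \ref{Ptwo} applies to $(X,S)$ with parameter $t$, and to $(g_sX,S)$ with parameter $t+s$. By Lemma \ref{Lconst}, the distances between $y$ and $z$ in $X$ and in $g_sX$ are both equal to $c_\infty d(\bar y,\bar z)+o(n^{1/4})$ in probability. It remains to rescale to unit area.
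\end{proof}

\end{document}
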